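\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ld}{\lambda}

\title[Gravity-capillary waves with non-localized data]{Gravity-capillary water waves with non-localized data: well-posedness and the exact loss of derivatives}
\author{Claude}
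\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Cauchy problem for gravity-capillary water waves of finite depth, in any horizontal dimension $d$, for data which are bounded with sufficiently many derivatives. No decay, periodicity or smallness is assumed. Regularity is preserved in spaces that measure the frequency $\ld$ on balls of radius $\sqrt\ld$. In Kato's uniformly local Sobolev spaces the problem is solvable with a loss of $\ell$ derivatives if and only if $\ell>d/4$. In Zygmund spaces the condition is $\ell\ge 3d/4$. The proof rests on a weighted contraction estimate, which also shows that the system is pseudo-local although its speed of propagation is infinite.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
A layer of ideal fluid in irrotational motion lies over a flat bottom and is subject to gravity $g>0$ and to surface tension. We choose units in which the depth at rest and the surface tension coefficient equal $1$. The fluid fills
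\[
\Omega(t)=\{(x,y)\in\R^d\times\R:\ -1<y<\eta(t,x)\},\qquad d\ge1 .
\]
Let $\psi$ be the value of the velocity potential on the free surface. The potential is the bounded harmonic function $\Phi$ with this trace and with $\partial_y\Phi=0$ on the bottom. The Dirichlet--Neumann operator is $G(\eta)\psi=(\partial_y\Phi-\nabla\eta\cdot\nabla_x\Phi)|_{y=\eta}$, and $U=(\eta,\psi)$ evolves by
\begin{equation}\label{ww}
\left\{
\begin{aligned}
\partial_t\eta&=G(\eta)\psi,\\
\partial_t\psi&=-g\eta+\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac12|\nabla\psi|^2+\frac12\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{1+|\nabla\eta|^2}.
\end{aligned}
\right.
\end{equation}
We abbreviate this system as $\partial_tU=F(U)$. The vertical and horizontal velocities at the surface are
\[
B=\frac{\nabla\eta\cdot\nabla\psi+G(\eta)\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]

The Cauchy problem with surface tension is well understood for data that decay or are periodic, and for bounded fluid domains. See Yosihara \cite{Yo}, Beyer--G\"unther \cite{BG}, Ambrose--Masmoudi \cite{AM}, Shatah--Zeng \cite{SZ}, Alazard--Burq--Zuily \cite{ABZ11}, de Poyferr\'e--Nguyen \cite{dPN} and the book \cite{LaBook}. Many natural waves are of neither kind. Examples are solitary waves with ripples at infinity \cite{Be}, and superpositions of trains with incommensurable wavelengths, whose evolution was computed by Wilkening--Zhao \cite{WZ}.

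Without surface tension, Alazard--Burq--Zuily \cite{ABZ16} proved well-posedness in the uniformly local Sobolev spaces of Kato \cite{Ka75}. Nguyen \cite{Ng} then showed that their contraction estimate holds with polynomial weights, so that distant data have little influence on a given region. Both results reflect the fact that gravity waves in finite depth have bounded group velocity. Capillary waves of frequency $\ld$ travel at a speed of order $\sqrt\ld$, and energy can reach a point from arbitrarily far away in any positive time. It is observed in \cite[Remark 2.4]{ABZ16} that the linearized equation then loses at least $3d/4$ derivatives in H\"older spaces, and that a theory in Kato's spaces is unlikely to exist. This leaves the following question.

\smallskip
(Q) \emph{Does \eqref{ww} have a solution for general bounded smooth data, and if so, how much regularity is lost?}
\smallskip

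To our knowledge existence was not known even for arbitrary data in $C_b^\infty(\R^d)$. The closest result we know is that of J.~Zhao \cite{Zh}, who treated bounded data for dispersive equations whose leading part is a constant coefficient Fourier multiplier. In \eqref{ww} the leading part is nonlocal and depends on the solution. We answer both parts of (Q) by turning the weighted estimates of \cite{Ng} into a tool for proving existence.

\subsection{Main results}
Fix a smooth radial function $\chi$ with $0\le\chi\le1$, $\chi(x)=1$ for $|x|\le1$ and $\chi(x)=0$ for $|x|\ge3/2$. The letters $\ld,\mu$ denote dyadic numbers $1,2,4,\dots$. We put $S_\ld=\chi(D/\ld)$, $P_1=S_1$ and $P_\ld=S_\ld-S_{\ld/2}$ for $\ld\geq2$. The Kato and Zygmund norms are
\[
\|f\|_{H^s_{ul}}=\sup_{x_0}\|\chi(\cdot-x_0)f\|_{H^s},\qquad \|f\|_{C^s_*}=\sup_\ld\ld^s\|P_\ld f\|_{L^\infty}.
\]

\begin{defi}
For $s\in\R$, $X^s$ is the space of tempered distributions $f$ such that
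\[
\|f\|_{X^s}:=\sup_{\ld}\ \sup_{x_0\in\R^d}\ \ld^s\|P_\ld f\|_{L^2(B(x_0,\sqrt\ld))}<\infty .
\]
\end{defi}

These spaces are a variant of those of \cite{Zh}. Frequency dependent windows appear earlier in the work of Marzuola--Metcalfe--Tataru \cite{MMT}. For $0\le s'<s$ one has (see Appendix \ref{app})
\begin{equation}\label{emb}
H^s+H^{s+d/4}_{ul}+C_*^{s+d/4}\ \subset\ X^s\ \subset\ H^{s'}_{ul}\cap C_*^{s-d/2}.
\end{equation}

\begin{nota}\label{nota}
1. For pairs $(\eta,\psi)$ we use
\[
\cH^s=H^{s+1}\times H^{s+\frac12},\qquad \cX^s=X^{s+1}\times X^{s+\frac12},\qquad \cC^s=C_*^{s+1}\times C_*^{s+\frac12},
\]
and likewise $\cH^s_{ul}$.

2. For $M\ge1$, $\cB^k(M)$ is the convex set of pairs with $\|U\|_{C^k_b}\le M$ and $1+\eta\ge1/M$.

3. We fix $m=2d+20$. A \emph{solution} on $[0,T]$ is a pair $U$, Lipschitz in time, which satisfies \eqref{ww} and stays in $\cB^{m+4}(M)$ for some $M$.

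4. Our weights are
\begin{equation}\label{weight}
w(x)=w_{L,x_0}(x)=\Big\langle\frac{x-x_0}{L}\Big\rangle^{-N},\qquad L\ge1,\quad x_0\in\R^d,\quad N>\frac d2 .
\end{equation}
Unless stated otherwise, $N=d+7$.
\end{nota}

\begin{theo}\label{main}
There is a number $s_d$, depending only on $d$, with the following property. Let $s\ge s_d$ and let $U_0\in\cX^s$ satisfy $1+\eta_0\ge h>0$. Then \eqref{ww} has a unique solution with datum $U_0$ on an interval $[0,T]$. The time $T\in(0,1]$ depends only on $g,d,h$ and a bound for $\|U_0\|_{\cX^{s_d}}$. The solution is continuous with values in $\cX^{s'}$ for all $s'<s$, and on $[0,T]$
\[
\|U(t)\|_{\cX^s}\le C\|U_0\|_{\cX^s},\qquad 1+\eta\ge 1/C ,
\]
where $C$ depends only on $g,d,s,h$ and a bound for $\|U_0\|_{\cX^s}$.
\end{theo}

The next statement gives the dependence on the data and the pseudo-local property.

\begin{theo}\label{contraction}
Let $s\ge s_d$. Let $U_1,U_2$ be solutions on $[0,T]$, $T\le1$, with $\|U_j(t)\|_{\cX^s}\le M$ and $1+\eta_j\ge1/M$. Then $u=U_1-U_2$ satisfies, on $[0,T]$ and for every weight \eqref{weight} with $N>d/2$,
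\begin{align}
\|u(t)\|_{\cX^2}&\le C\|u(0)\|_{\cX^2},\label{lip}\\
\|wu(t)\|_{\cH^0}&\le C_N\big(\|wu(0)\|_{\cH^0}+L^{-2s}\big).\label{wlip}
\end{align}
If $u(0)$ vanishes on $B(x_0,R)$ with $R\ge1$, then for every $\eps>0$
\begin{equation}\label{pseudolocal}
\|\chi(\cdot-x_0)u(t)\|_{\cH^0}\le C_\eps R^{-2s+\eps}.
\end{equation}
Besides the indicated parameters, the constants depend only on $g,d,s,M$.
\end{theo}

In the classical scales these results read as follows.

\begin{coro}\label{coro}
Let $s\ge s_d$ and $\inf(1+\eta_0)>0$. In each case below there is a unique solution on some interval $[0,T]$, and it has the stated property.
\begin{enumerate}
\item[(i)] If $U_0\in C^\infty_b(\R^d)$, then $U\in C_b^\infty([0,T]\times\R^d)$.
\item[(ii)] If $U_0\in\cH^{s+\ell}_{ul}$ with $\ell>d/4$, then $U\in C([0,T];\cH^s_{ul})$.
\item[(iii)] If $U_0\in\cC^{s+d/4}$, then $U\in L^\infty([0,T];\cC^{s-d/2})$.
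\item[(iv)] If $U_0\in\cX^s$ is almost periodic, then $U(t)$ is almost periodic, and its frequency module is contained in that of $U_0$.
\end{enumerate}
\end{coro}

The losses in (ii) and (iii) cannot be reduced for the nonlinear system.

\begin{theo}\label{sharp}
Let $s\ge3s_d+4$. There are $C^\infty$ data, arbitrarily small in $\cH_{ul}^{s+d/4}\cap\cC^{s+d/4}$, whose solution satisfies
\[
U\notin L^\infty([0,T'];\cH^s_{ul}),\qquad U\notin L^\infty([0,T'];\cC^{s-d/2+\eps})
\]
for all $T'\in(0,T]$ and all $\eps>0$.
\end{theo}

In particular \eqref{ww} is ill-posed in Kato's spaces, as was expected in \cite{ABZ16}.

\begin{rema}
We do not optimize $s_d$. It is far above the thresholds known for decaying data \cite{ABZ11,dPN}. As in \cite{ABZ16,Ng}, $\psi$ itself is bounded; a uniform current can be added by a Galilean change of frame. Unlike those papers, we assume that the bottom is flat.
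\end{rema}

\subsection{Interpretation of the results}
1. During a unit of time, a packet of frequency $\ld$ travels a distance of order $\sqrt\ld$. A ball of that radius contains about $\ld^{d/2}$ unit cells, and their energy can be focused into a single cell. The $L^2$ norm in that cell is then multiplied by $\ld^{d/4}$. This accounts for the definition of $X^s$ and for the number $d/4$. Likewise, only frequencies above $R^2$ can cross a distance $R$, and they have size $R^{-2s}$. This accounts for \eqref{pseudolocal}.

2. For gravity waves, conjugating the system by a weight produces a bounded error, and the weighted estimate of \cite{Ng} closes by itself. With surface tension the error is an operator of order $1/2$ and of size $1/L$. The same exchange between half a derivative and one power of $|x|$ appears in Zhu's work on decaying solutions \cite{Zhu}. For a decaying weight the estimate never closes at a fixed scale $L$, since each norm calls for a higher one. But the error is bounded on frequencies below $L^2$, and higher frequencies are controlled by the windows larger than $L$. We therefore use all the scales $L\sim\sqrt\ld$ together.

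\subsection{Plan of the proof}
In Section \ref{sec:2} we study the linearized operator with weights. As in \cite{Ng}, the point is that the Dirichlet--Neumann operator tolerates weights. All constants depend only on sup norms of the background. In Section \ref{sec:3} we prove that the linearized flow is bounded on $\cX^\sigma$ for a range of small $\sigma$. In Section \ref{sec:4} we reach high regularity by differentiating \eqref{ww} in time, and we prove the theorems. The use of time derivatives and of the Hessian of the energy for capillary waves goes back to Rousset--Tzvetkov \cite{RT}; see also \cite{LaBook,MRT}. The focusing packets used for Theorem \ref{sharp} are in the spirit of the linear examples in \cite{BS,ABZ16}. The properties of $X^s$ are collected in Appendix \ref{app}.

\section{A weighted description of the linearized system}\label{sec:2}

\begin{nota}
We set $j_0=d+3$ and $r=3j_0/2$. We write $a\les b$ for $a\le Cb$, where $C$ may depend on $g,d,M,N$ and on regularity indices, but never on $L$, $x_0$ or $\ld$. A map defined on $\{U\in C^k_b:\ \inf(1+\eta)>0\}$ is \emph{uniformly smooth} if it is $C^\infty$ and each of its derivatives, including that of order zero, is bounded on every $\cB^k(M)$. We denote the $L^2$ pairing by $\langle\cdot,\cdot\rangle$.
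\end{nota}

\subsection{The Dirichlet--Neumann operator}

\begin{lemm}\label{DN}
\begin{enumerate}
\item[(i)] For $k\ge1$, the maps $U\mapsto G(\eta)\psi,\ B,\ V,\ F(U)$ are uniformly smooth from $C_b^{k+2}$ to $C_b^k$.
\item[(ii)] For $-\frac12\le\rho\le r+3$, the map $\eta\mapsto G(\eta)$ is uniformly smooth from $C^m_b$ to $\cL(H^{\rho+1},H^\rho)$. On $\cB^m(M)$, the operator $G(\eta)$ is symmetric and nonnegative, and
\[
\|f\|_{H^{1/2}}^2\les\langle G(\eta)f,f\rangle+\|f\|_{L^2}^2 .
\]
\item[(iii)] There is $L_0=L_0(M,N)$ such that for $L\ge L_0$ the map
\[
\eta\mapsto wG(\eta)w^{-1}-G(\eta)\in\cL(H^1,H^1)
\]
and each of its derivatives are $O(1/L)$ on $\cB^m(M)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The substitution $y=-1+z(1+\eta(x))$ maps the strip $\R^d\times(0,1)$ onto the fluid. Laplace's equation becomes $\mathcal E\Phi:=\dv_{x,z}(\mathbf M\nabla_{x,z}\Phi)=0$, with the uniformly elliptic matrix
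\[
\mathbf M=\begin{pmatrix}(1+\eta)I&-z\nabla\eta\\-z\nabla\eta^T&\dfrac{1+z^2|\nabla\eta|^2}{1+\eta}\end{pmatrix},
\]
and $G(\eta)f=e_z\cdot\mathbf M\nabla_{x,z}\Phi|_{z=1}$. Consider the map $\Phi\mapsto(\mathcal E\Phi,\Phi|_{z=1})$ on functions with $\partial_z\Phi|_{z=0}=0$.

By Poincar\'e's inequality in $z$, the Lax--Milgram lemma and local elliptic regularity, this map is an isomorphism
\begin{equation}\label{iso}
H^{\rho+3/2}\longrightarrow H^{\rho-1/2}\times H^{\rho+1}(\R^d),\qquad \tfrac12\le\rho\le r+3 .
\end{equation}
The norm of the inverse is bounded in terms of $M$, because the local estimates are uniform in $x$. By the maximum principle and Schauder's estimates, the map is also an isomorphism from $C_b^{k+1,1/2}$ onto $C_b^{k-1,1/2}\times C_b^{k+1,1/2}$ when $\eta\in C^{k+2}_b$, again with uniform bounds. It depends smoothly on $\eta$, and so does its inverse. This gives (i), and the first claim of (ii) for $\rho\ge1/2$. The case $\rho=-1/2$ follows in the same way from the variational formulation, and the remaining values by interpolation. The other claims of (ii) follow from $\langle G(\eta)f,f'\rangle=\iint\mathbf M\nabla\Phi\cdot\nabla\Phi'$, the trace theorem and Poincar\'e's inequality.

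For (iii), note that $\nabla w/w$ and all its derivatives are $O(1/L)$. Hence $w\mathcal Ew^{-1}=\mathcal E+\mathcal R$, where $\mathcal R$ is of first order with coefficients $O(1/L)$ in $C_b^{m-2}$. The condition at $z=0$ is unchanged by the conjugation. For large $L$, \eqref{iso} remains an isomorphism with $\mathcal E+\mathcal R$ in place of $\mathcal E$.

Let $f\in H^1$ and let $\Phi\in H^{3/2}$ be its harmonic extension. The harmonic extension of $w^{-1}f$ is $w^{-1}(\Phi+\Psi)$, where
\[
(\mathcal E+\mathcal R)\Psi=-\mathcal R\Phi,\qquad \Psi|_{z=1}=0,\qquad \partial_z\Psi|_{z=0}=0 .
\]
By \eqref{iso} with $\rho=1$, we have $\|\Psi\|_{H^{5/2}}\les L^{-1}\|f\|_{H^1}$. Now
\[
wG(\eta)w^{-1}f-G(\eta)f=e_z\cdot\mathbf M\nabla_{x,z}\Psi|_{z=1}+\frac{\nabla w}{w}\cdot\nabla\eta\,f ,
\]
and the trace theorem gives the bound. All the operators in this formula depend smoothly on $\eta$, and each differentiated term retains a factor $O(1/L)$. This gives the bound for the derivatives.
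\end{proof}

The construction in (iii) extends $G(\eta)$ to $w^{-1}H^1$. On bounded smooth functions it agrees with the original definition, by uniqueness for the conjugated problem and because $w\in L^2$.

\subsection{The linearized operator}
Let $u=(\zeta,\varphi)$ and $\vartheta=\varphi-B\zeta$. Lannes' formula \cite{La05} says that the differential of $G(\eta)\psi$ in the direction $u$ is $G(\eta)\vartheta-\dv(V\zeta)$. It expresses that the variation of the potential is harmonic with trace $\vartheta$, and requires no decay. It gives
\begin{equation}\label{DF}
DF(U)u=\begin{pmatrix}G(\eta)\vartheta-\dv(V\zeta)\\[1mm] \dv(\mathbf a\nabla\zeta)-(g+B\dv V)\zeta-V\cdot\nabla\varphi+BG(\eta)\vartheta\end{pmatrix},
\end{equation}
where $\mathbf a=(1+|\nabla\eta|^2)^{-3/2}\big((1+|\nabla\eta|^2)I-\nabla\eta\otimes\nabla\eta\big)$ is positive definite.

\begin{lemm}\label{lin}
\begin{enumerate}
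\item[(i)] For $-\frac32\le\rho\le r+2$, the map $U\mapsto DF(U)$ is uniformly smooth from $C^m_b$ to $\cL(\cH^{\rho+3/2},\cH^\rho)$.
\item[(ii)] For $L\ge L_0$, the map $U\mapsto wDF(U)w^{-1}-DF(U)\in\cL(\cH^{1/2},\cH^0)$ and each of its derivatives are $O(1/L)$ on $\cB^m(M)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (i) follows from \eqref{DF} and Lemma \ref{DN} (i), (ii). For (ii), recall that $\cH^{1/2}=H^{3/2}\times H^1$ and $\cH^0=H^1\times H^{1/2}$. The terms containing $G(\eta)\vartheta$ are covered by Lemma \ref{DN} (iii). The term $\dv(\mathbf a\nabla\zeta)$ contributes a first order operator acting on $\zeta$, which maps $H^{3/2}$ to $H^{1/2}$. The terms $\dv(V\zeta)$ and $V\cdot\nabla\varphi$ contribute multiplications. All these coefficients are $O(1/L)$.
\end{proof}

For $U_1,U_2\in\cB^{m+4}(M)$ we set
\begin{equation}\label{A}
A=\int_0^1DF\big(\theta U_1+(1-\theta)U_2\big)\,d\theta .
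\end{equation}
Thus $F(U_1)-F(U_2)=A(U_1-U_2)$, and $A=DF(U)$ when $U_1=U_2=U$. We also set, for $u=(\zeta,\varphi)$ and $u'=(\zeta',\varphi')$,
\[
\Gamma u=\big((1-\Delta)^{-1}\varphi,-\zeta\big),\qquad A^\sharp=A+K\Gamma,\qquad E(u,u')=\langle(A^\sharp u)_1,\varphi'\rangle-\langle(A^\sharp u)_2,\zeta'\rangle .
\]
The operator $\Gamma$ is bounded on every $\cH^\rho$. After increasing $L_0$, we have $w\Gamma w^{-1}-\Gamma=O(1/L)$ in $\cL(\cH^0,\cH^0)$.

\begin{lemm}\label{elliptic}
If $K=K(M)$ is large enough, the following hold.
\begin{enumerate}
\item[(i)] $E$ is an inner product on $\cH^0$, equivalent to the usual one.
\item[(ii)] $A^\sharp:\cH^{\rho+3/2}\to\cH^\rho$ is an isomorphism for $-\frac32\le\rho\le r$. After increasing $L_0$, so is $wA^\sharp w^{-1}:\cH^{3/2}\to\cH^0$ for $L\ge L_0$. The inverses have norm $\les1$.
\item[(iii)] $A^\sharp$, with domain $\cH^{3/2}$, is skew-adjoint on $(\cH^0,E)$.
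\end{enumerate}
\end{lemm}

\begin{proof}
(i) By \eqref{DF}, the contribution of $DF(U)$ to $E(u,u')$ is
\[
\langle G(\eta)\vartheta,\vartheta'\rangle+\langle\mathbf a\nabla\zeta,\nabla\zeta'\rangle+\langle V\zeta,\nabla\varphi'\rangle+\langle V\zeta',\nabla\varphi\rangle+\langle(g+B\dv V)\zeta,\zeta'\rangle .
\]
This form is symmetric and bounded on $\cH^0$. The terms containing $\nabla\varphi$ are $O(\|\zeta\|_{H^{1/2}}\|\varphi\|_{H^{1/2}})$ when $u'=u$. By Lemma \ref{DN} (ii), the form is then at least
\[
c\|u\|_{\cH^0}^2-C\big(\|\zeta\|_{H^{1/2}}^2+\|\varphi\|_{L^2}^2\big).
\]
These properties survive the average in \eqref{A}. The term $K\Gamma$ adds $K(\|\zeta\|_{L^2}^2+\|\varphi\|_{H^{-1}}^2)$, and interpolation gives (i).

(ii) The pairing used to define $E$ identifies $\cH^{-3/2}=H^{-1/2}\times H^{-1}$ with the dual of $\cH^0$. The case $\rho=-3/2$ is therefore the Lax--Milgram lemma. Let $\tau_y$ be the translation by $y\in\R^d$. Since the bottom is flat, $\tau_yDF(U)\tau_{-y}=DF(\tau_yU)$. By Lemma \ref{lin} (i), $\tau_yA\tau_{-y}-A=O(|y|)$ in $\cL(\cH^n,\cH^{n-3/2})$ for the integers $0\le n\le r+2$. The identity
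\[
A^\sharp(\tau_yu-u)=(\tau_y-1)A^\sharp u-(\tau_yA\tau_{-y}-A)\tau_yu
\]
shows, by difference quotients, that the isomorphism $\cH^n\to\cH^{n-3/2}$ implies the one for $n+1$. Interpolating the inverses gives all $\rho$. The weighted statement follows from Lemma \ref{lin} (ii) and a Neumann series.

(iii) For $u,u'\in\cH^{3/2}$,
\[
E(u,A^\sharp u')=\langle(A^\sharp u)_1,(A^\sharp u')_2\rangle-\langle(A^\sharp u)_2,(A^\sharp u')_1\rangle
\]
is antisymmetric in $(u,u')$. A densely defined skew-symmetric operator which is onto is skew-adjoint.
\end{proof}

\subsection{Estimates in the spaces $\cX^s$}

\begin{prop}\label{bounds}
Let $2\le\tau\le7/2$, $u\in\cX^{\tau+3/2}$, $U\in\cB^{m+4}(M)$ and $p\ge1$. Then
\begin{align}
\|D^pF(U)(u,u_2,\dots,u_p)\|_{\cX^\tau}&\les\|u\|_{\cX^{\tau+3/2}}\prod_{i=2}^p\|u_i\|_{C^m_b},\label{multi}\\
\|u\|_{\cX^{\tau+3/2}}&\les\|Au\|_{\cX^\tau}+\|u\|_{\cX^\tau},\label{ell}
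\end{align}
for every operator $A$ of the form \eqref{A}.
\end{prop}

\begin{proof}
By Lemma \ref{lin}, the operator $u\mapsto D^pF(U)(u,u_2,\dots,u_p)$ satisfies the hypotheses of Proposition \ref{transfer} with $(a,b)=(3/2,0)$. This gives \eqref{multi}. The same proposition applies to $\Gamma$ with $(a,b)=(0,0)$. By Lemma \ref{elliptic} (ii) it applies to $(A^\sharp)^{-1}$ with $(a,b)=(0,3/2)$. Since $u=(A^\sharp)^{-1}(Au+K\Gamma u)$, we obtain \eqref{ell}.
\end{proof}

\section{Weighted contraction for the linearized flow}\label{sec:3}

In this section $U_1,U_2$ are solutions on $[0,T]$, $T\le1$, with values in $\cB^{m+4}(M)$. We define $A(t)$, $A^\sharp(t)$ and $E_t$ as above and study
\begin{equation}\label{lineq}
\partial_tu=A(t)u+f .
\end{equation}
By Lemma \ref{DN} (i), $\partial_tU_j$ and $\partial_t^2U_j$ are bounded in $C^m_b$. Hence $A(t)$ is a $C^1$ function of $t$ in the spaces of Lemma \ref{lin} (i), with derivative $\les1$. In particular
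\begin{equation}\label{Edot}
|\dot E_t(u,u)|\les E_t(u,u).
\end{equation}

We shall use the following case of a theorem of Kato \cite[Proposition 3.4 and Theorem 6.1]{Ka70}. Let $A^\sharp(t)$ be skew-adjoint on a Hilbert space $H$ for equivalent inner products satisfying \eqref{Edot}. Let $Y\subset H$ be dense and continuously embedded, and let $A^\sharp(\cdot)$ be norm continuous in $\cL(Y,H)$. Suppose that there is a $C^1$ family of isomorphisms $\mathsf S(t):Y\to H$ with $\mathsf SA^\sharp\mathsf S^{-1}=A^\sharp$. Then $A^\sharp(t)$ generates an evolution operator which is strongly continuous on $Y$. Its norm on $Y$ is controlled by the constants in these hypotheses.

\begin{lemm}\label{energy}
\begin{enumerate}
\item[(i)] For $u(0)\in\cH^r$ and $f\in C([0,T];\cH^r)$, equation \eqref{lineq} has a solution $u\in C([0,T];\cH^r)$, and
\[
\|u(t)\|_{\cH^r}\les\|u(0)\|_{\cH^r}+\int_0^t\|f\|_{\cH^r}\,dt' .
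\]
\item[(ii)] Let $L\ge L_0$. If $u$ solves \eqref{lineq} with $wu\in C([0,T];\cH^{3/2})$ and $wf\in C([0,T];\cH^0)$, then
\begin{equation}\label{flux}
\|wu(t)\|_{\cH^0}\les\|wu(0)\|_{\cH^0}+\int_0^t\Big(\|wf\|_{\cH^0}+\frac1L\|wu\|_{\cH^{1/2}}\Big)dt' .
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
For (i), apply Kato's theorem with $H=\cH^0$, $Y=\cH^r$ and $\mathsf S=(A^\sharp)^{j_0}$. The hypotheses follow from Lemma \ref{elliptic}. The difference $A-A^\sharp=-K\Gamma$ is bounded on $\cH^r$, and Duhamel's formula takes care of it and of $f$.

For (ii), the function $v=wu$ satisfies
\[
\partial_tv-A^\sharp v=(wAw^{-1}-A)v-K\Gamma v+wf .
\]
By Lemma \ref{lin} (ii), the $\cH^0$ norm of the right side is $\les L^{-1}\|v\|_{\cH^{1/2}}+\|v\|_{\cH^0}+\|wf\|_{\cH^0}$. We differentiate $E_t(v,v)$, use $E_t(v,A^\sharp v)=0$ and \eqref{Edot}, and apply Gronwall's lemma.
\end{proof}

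The last term of \eqref{flux} loses half a derivative. The next proposition removes this loss, and is the main step of the paper.

\begin{prop}\label{key}
Let $2\le\sigma\le7/2$. Let $u$ and $f$ be bounded in $\cX^\sigma$, continuous with values in $\cX^{\sigma'}$ for $\sigma'<\sigma$, and related by \eqref{lineq}. Then
\[
\|u(t)\|_{\cX^\sigma}\les I(t):=\|u(0)\|_{\cX^\sigma}+\int_0^t\|f\|_{\cX^\sigma}\,dt' .
\]
\end{prop}

\begin{proof}
Fix $\ld$ and $x_0$. Let $w$ be the weight centered at $x_0$ with $L=L_0\sqrt\ld$, and let $\Pi=\Pi_{\ld,x_0}$ be the operator \eqref{Pi}.

\emph{Step 1. The smooth part.} Let $u^\sharp$ be the solution given by Lemma \ref{energy} (i) with datum $\Pi u(0)$ and source $\Pi f$. By \eqref{split2},
\begin{equation}\label{usharp}
\|u^\sharp(t)\|_{\cH^r}\les\ld^{r-\sigma}I(t).
\end{equation}

\emph{Step 2. The remainder.} The function $u^\flat=u-u^\sharp$ solves \eqref{lineq} with datum $(1-\Pi)u(0)$ and source $(1-\Pi)f$. Since $\sigma>3/2$, Lemma \ref{energy} (ii) applies. Together with \eqref{split2} it gives
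\begin{equation}\label{uflat}
\|wu^\flat(t)\|_{\cH^0}\les\ld^{-\sigma}I(t)+\ld^{-1/2}\int_0^t\|wu^\flat\|_{\cH^{1/2}}\,dt' .
\end{equation}
We write $u^\flat=S_\ld u^\flat+(1-S_\ld)u-(1-S_\ld)u^\sharp$ and estimate the three terms by \eqref{bern}, \eqref{split1} and \eqref{usharp} respectively:
\[
\ld^{-1/2}\|wu^\flat\|_{\cH^{1/2}}\les\|wu^\flat\|_{\cH^0}+\ld^{-\sigma}\|u\|_{\cX^\sigma}+\ld^{-\sigma}I .
\]
Inserting this in \eqref{uflat} and applying Gronwall's lemma, we find
\begin{equation}\label{uflat2}
\|wu^\flat(t)\|_{\cH^0}\les\ld^{-\sigma}\Big(I(t)+\int_0^t\|u\|_{\cX^\sigma}\,dt'\Big).
\end{equation}

\emph{Step 3. All scales together.} By \eqref{converse}, the part of $\|u(t)\|_{\cX^\sigma}$ indexed by $(\ld,x_0)$ is
\[
\les\ld^\sigma\|wu^\flat(t)\|_{\cH^0}+\ld^{\sigma-r}\|u^\sharp(t)\|_{\cH^r}.
\]
The bounds \eqref{usharp} and \eqref{uflat2} are uniform in $(\ld,x_0)$. Taking the supremum gives $\|u(t)\|_{\cX^\sigma}\les I(t)+\int_0^t\|u\|_{\cX^\sigma}\,dt'$. A second use of Gronwall's lemma completes the proof.
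\end{proof}

\section{Proof of the main results}\label{sec:4}

Put $k(s)=m+4+\lceil2s/3\rceil$. By \eqref{emb} we can fix $s_d\ge4$ so large that
\begin{equation}\label{sd}
\cX^s\subset C_b^{k(s+1)+2}\qquad\text{for all }s\ge s_d .
\end{equation}

\subsection{Proof of Theorem \ref{contraction} and of uniqueness}
The difference $u$ of two solutions satisfies \eqref{lineq} with $f=0$. Proposition \ref{key} with $\sigma=2$ gives \eqref{lip}. This uses only the bounds in $\cB^{m+4}(M)$, so it proves uniqueness among all solutions in the sense of Notation \ref{nota}.

Estimate \eqref{wlip} is trivial for $L\le L_0$. For $L\ge L_0$, choose $\ld$ with $\sqrt\ld\le L<2\sqrt\ld$. By \eqref{bern} and \eqref{split1},
\[
L^{-1}\|wu\|_{\cH^{1/2}}\les\|wu\|_{\cH^0}+L^{-2s}\|u\|_{\cX^s}.
\]
Now \eqref{wlip} follows from \eqref{flux} and Gronwall's lemma.

If $u(0)=0$ on $B(x_0,R)$ and $L\le R$, then $\|wu(0)\|_{\cH^0}\les(L/R)^NR^{d/2}$. We take $L=R^{1-\delta}$ with $0<\delta<1$ and $2s\delta\le\eps$, and then $N$ with $\delta N\ge2s+d/2$. This gives \eqref{pseudolocal}. \qed

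\subsection{An a priori estimate}

\begin{prop}\label{apriori}
Let $s\ge4$. Let $U\in C^\infty([0,T];H^\infty)$, $T\le1$, be a solution with values in $\cB^{k(s)}(M)$. Then $\|U(t)\|_{\cX^s}\le C(s,M)\|U(0)\|_{\cX^s}$.
\end{prop}

\begin{proof}
For $\gamma=(i,\alpha)$ write $\partial^\gamma=\partial_t^i\partial_x^\alpha$ and $[\gamma]=\frac32i+|\alpha|$. Multi-indices are ordered componentwise. For $\gamma\ne0$ the chain rule gives
\begin{equation}\label{chain}
\partial_t\partial^\gamma U=DF(U)\partial^\gamma U+R_\gamma .
\end{equation}
Here $R_\gamma$ is a sum of terms $D^pF(U)(\partial^{\gamma_1}U,\dots,\partial^{\gamma_p}U)$ with $p\ge2$, $\gamma_l\ne0$ and $\sum\gamma_l=\gamma$. For $\gamma=0$ we use \eqref{chain} with $R_0=0$ and with $DF(U)$ replaced by the operator \eqref{A} for the pair $(U,0)$. This is legitimate since $F(0)=0$.

By Lemma \ref{DN} (i), a time derivative costs at most two space derivatives in $C_b^k$ norms. Since $2i+|\alpha|\le\frac43[\gamma]$, the definition of $k(s)$ shows that $\|\partial^\gamma U\|_{C_b^m}\les1$ when $[\gamma]\le s/2$. If $[\gamma]\le s$, this bound covers all the factors but one in each term of $R_\gamma$. The forms $D^pF(U)$ are symmetric, so \eqref{multi} can be applied with the remaining factor in first position. We get
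\begin{equation}\label{Rgamma}
\|R_\gamma\|_{\cX^\tau}\les\sum_{\gamma'\le\gamma,\ \gamma'\ne\gamma}\|\partial^{\gamma'}U\|_{\cX^{\tau+3/2}},\qquad 2\le\tau\le\tfrac72,\quad[\gamma]\le s .
\end{equation}

\emph{Step 1. Space derivatives control time derivatives.} We claim that
\begin{equation}\label{forward}
\|\partial_t^iU\|_{\cX^\rho}\les\|U\|_{\cX^{\rho+3i/2}}\qquad\text{if }\rho\ge2\text{ and }\rho+\tfrac32i\le s .
\end{equation}
This is trivial for $i=0$. Write $\rho=\tau+n$ with $2\le\tau<3$ and $n$ an integer. We apply \eqref{chain}, \eqref{multi} and \eqref{Rgamma} to $\gamma=(i,\alpha)$ with $|\alpha|\le n$. In view of \eqref{equiv}, this yields
\[
\|\partial_t^{i+1}U\|_{\cX^\rho}\les\sum_{i'\le i}\|\partial_t^{i'}U\|_{\cX^{\rho+3/2}},
\]
and the claim follows by induction.

\emph{Step 2. Time derivatives control space derivatives.} Write $s=\sigma+\frac32j$ with $2\le\sigma<\frac72$ and $j\ge1$ an integer. Let $0\le i<j$ and write $s-\frac32(i+1)=\tau+n$ as before. For $\gamma=(i,\alpha)$ with $|\alpha|\le n$, \eqref{ell} and \eqref{chain} give
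\[
\|\partial^\gamma U\|_{\cX^{\tau+3/2}}\les\|\partial_t\partial^\gamma U\|_{\cX^\tau}+\|R_\gamma\|_{\cX^\tau}+\|\partial^\gamma U\|_{\cX^\tau}.
\]
We have $\tau+\frac32+[\gamma]\le s$, and $[\gamma']\le[\gamma]-1$ in \eqref{Rgamma}. By \eqref{forward}, the last two terms are therefore $\les\|U\|_{\cX^{s-1}}$. Summing over $\alpha$,
\[
\|\partial_t^iU\|_{\cX^{s-3i/2}}\les\|\partial_t^{i+1}U\|_{\cX^{s-3(i+1)/2}}+\|U\|_{\cX^{s-1}}.
\]
We combine these inequalities for $0\le i<j$ and interpolate $\cX^{s-1}$ between $\cX^s$ and $\cX^2$. The result is
\begin{equation}\label{backward}
\|U\|_{\cX^s}\les\|\partial_t^jU\|_{\cX^\sigma}+\|U\|_{\cX^2}.
\end{equation}

\emph{Step 3. Propagation.} Take $\gamma=(j,0)$. Every $\gamma'$ in \eqref{Rgamma} now has $[\gamma']\le[\gamma]-\frac32$. Hence $\|R_\gamma\|_{\cX^\sigma}\les\|U\|_{\cX^s}$ by \eqref{forward}. Proposition \ref{key}, applied to \eqref{chain}, and \eqref{forward} at $t=0$ give
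\[
\|\partial_t^jU(t)\|_{\cX^\sigma}\les\|U(0)\|_{\cX^s}+\int_0^t\|U\|_{\cX^s}\,dt' .
\]
Applied to \eqref{chain} with $\gamma=0$, the same proposition gives $\|U(t)\|_{\cX^2}\les\|U(0)\|_{\cX^2}$. We conclude by \eqref{backward} and Gronwall's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use the following facts about decaying data, which combine the existence theorem of \cite{ABZ11} with the blow-up criterion of \cite{dPN}. A datum in $H^\infty(\R^d)$ with $\inf(1+\eta)>0$ has a maximal solution in $C^\infty([0,T^*);H^\infty)$. If $T^*<\infty$, this solution does not stay in any set $\cB^3(M)$. No quantitative estimate from those papers is needed.

For dyadic $n$, let $U_0^n=\chi(\cdot/n)S_nU_0\in H^\infty$. By Appendix \ref{app}, $\|U_0^n\|_{\cX^{s'}}\le C_{s'}\|U_0\|_{\cX^{s'}}$ for $s_d\le s'\le s$. Also $U_0^n\to U_0$ locally uniformly, and $1+\eta_0^n\ge\min(1,h/2)$ for large $n$. Let $U^n$ be the corresponding solutions.

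Put $k=k(s_d)$. Choose $M\ge2$, depending on $h$ and $\|U_0\|_{\cX^{s_d}}$, such that $U_0^n\in\cB^k(M/2)$ for large $n$. As long as $t\le1$ and $U^n$ stays in $\cB^k(M)$, Proposition \ref{apriori} bounds $U^n$ in $\cX^{s_d}$. By \eqref{sd} it is then bounded in $C_b^{k+2}$, and by Lemma \ref{DN} (i) $\partial_tU^n$ is bounded in $C^k_b$. These bounds do not depend on $n$. So there is $T\in(0,1]$, independent of $n$, before which $U^n$ can neither leave $\cB^k(M)$ nor cease to exist.

By \eqref{sd}, a bound in $\cX^{s'}$ with $s'\ge s_d$ supplies the hypothesis of Proposition \ref{apriori} at every level up to $s'+1$. After finitely many steps we obtain $\|U^n(t)\|_{\cX^s}\le C\|U_0\|_{\cX^s}$ on the same interval $[0,T]$.

By the Arzel\`a--Ascoli theorem a subsequence converges locally in $C^k$, uniformly in time, to some $U$. The flattened harmonic extensions of $\psi^n$ are bounded in $C_b^{k}$. They converge locally to the extension of $\psi$, because the bounded solution of the elliptic problem is unique. Hence $G(\eta^n)\psi^n\to G(\eta)\psi$ locally, and $U$ solves \eqref{ww}. The bound in $\cX^s$ passes to the limit, since $P_\ld U^n\to P_\ld U$ locally for each $\ld$. Finally, $U$ is Lipschitz in time with values in $C_b^k\subset\cX^2$. By interpolation it is continuous in $\cX^{s'}$ for $s'<s$. \qed

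\subsection{Proof of Corollary \ref{coro}}
Statements (i)--(iii) follow from Theorem \ref{main} and \eqref{emb}. For (i) we use that $T$ does not depend on $s$, and we obtain the time derivatives from the equation.

For (iv), suppose that a sequence of translates $U_0(\cdot+y_n)$ converges uniformly. It is bounded in $\cX^s$, so by interpolation it is a Cauchy sequence in $\cX^2$. By \eqref{lip} and interpolation again, $U(t,\cdot+y_n)$ converges uniformly. Bochner's characterization of almost periodicity and the usual criterion for the inclusion of frequency modules give (iv). \qed

\subsection{Proof of Theorem \ref{sharp}}
Let $T$ be an existence time common to all data with $\|U_0\|_{\cX^{s_d}}\le1$ and $1+\eta_0\ge1/2$.

\emph{Step 1. Linear packets.} Let $\omega(\xi)^2=(g+|\xi|^2)|\xi|\tanh|\xi|$. Fix a nonzero even function $a\ge0$ in $C_0^\infty(\{3/4<|\xi|<1\})$. For $\ld\ge2$ define $f_\ld$ by $\widehat f_\ld(\xi)=\ld^{-d/2}a(\xi/\ld)$. Then $P_\mu f_\ld$ equals $f_\ld$ if $\mu=\ld$, and vanishes otherwise. The pair
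\[
Z_\ld(t)=\ld^{-1}\Big(\cos(t\omega(D))f_\ld,\ -\frac{g-\Delta}{\omega(D)}\sin(t\omega(D))f_\ld\Big)
\]
solves $\partial_tZ=DF(0)Z$, and $\|Z_\ld(t)\|_{\cH^\rho}\les\ld^\rho$ for all $t$ and $\rho$.

Fix $t_*\in(0,T]$. On the support of $a$, the function $\ld^{-3/2}\omega(\ld\xi)$ converges in $C^\infty$ to $|\xi|^{3/2}$, whose gradient does not vanish and whose Hessian is nondegenerate. By stationary phase, $\|e^{\pm it_*\omega(D)}f_\ld\|_{L^\infty}\le C(t_*)\ld^{-d/4}$. The same bound holds for derivatives and for the second component, with the corresponding powers of $\ld$. Consequently
\begin{equation}\label{disp}
\|Z_\ld(-t_*)\|_{\cH^{s+d/4}_{ul}}+\|Z_\ld(-t_*)\|_{\cC^{s+d/4}}\le C(t_*)\ld^s .
\end{equation}
By non-stationary phase, $Z_\ld(-t_*)$ is $O(\ld^{-\infty})$ in every Sobolev norm outside a shell $ct_*\sqrt\ld\le|x|\le Ct_*\sqrt\ld$. These shells have bounded overlap.

For a large dyadic $\Lambda$, let $J$ be the number of dyadic $\ld\in[\Lambda^{3/4},\Lambda]$, so that $J\sim\log\Lambda$. Set
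\[
W(t)=J^{-1/4}\sum_{\Lambda^{3/4}\le\ld\le\Lambda}\ld^{-s}Z_\ld(t-t_*),\qquad U_0^*=\chi(\cdot/\Lambda)W(0).
\]
Then $U_0^*\in C_0^\infty$, and $U_0^*-W(0)=O(\Lambda^{-\infty})$ in every Sobolev norm. By \eqref{disp} and the bounded overlap,
\begin{equation}\label{small}
\|U_0^*\|_{\cH_{ul}^{s+d/4}}+\|U_0^*\|_{\cC^{s+d/4}}\le C(t_*)J^{-1/4}.
\end{equation}

The first component of $W(t_*)$ is $\eta_W=J^{-1/4}\sum\ld^{-s-1}f_\ld$. Its terms have disjoint spectra contained in $\{|\xi|\le\Lambda\}$, and $(1-\chi)\eta_W=O(\Lambda^{-\infty})$ in every Sobolev norm. Therefore
\begin{equation}\label{large}
\|S_\Lambda(\chi\eta_W)\|_{H^{s+1}}\ge cJ^{1/4},\qquad P_\Lambda\eta_W(0)\ge cJ^{-1/4}\Lambda^{d/2-s-1}.
\end{equation}

\emph{Step 2. The nonlinear solution follows the linear one.} Let $U^*$ be the solution with datum $U_0^*$. By Theorem \ref{main} and \eqref{emb},
\[
\|U^*(t)\|_{\cX^{s_d}}\les\|U_0^*\|_{\cH^{s_d}}\les\Lambda^{-\frac34(s-s_d)}.
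\]
By Taylor's formula and \eqref{multi},
\[
\|F(U^*)-DF(0)U^*\|_{\cX^2}\les\Lambda^{-\frac32(s-s_d)}\le\Lambda^{-s-2},
\]
where we used $s\ge3s_d+4$. Proposition \ref{key} with $A=DF(0)$ shows that, for $\Lambda$ large in terms of $t_*$,
\begin{equation}\label{close}
\|U^*(t_*)-W(t_*)\|_{\cX^2}\les\Lambda^{-s-2}.
\end{equation}

\emph{Step 3. Superposition.} Let $\delta>0$ be small. We perform the construction for $t_*=t_n=T/n$, and we index the resulting objects by $n$. We take $\Lambda_n\to\infty$ so fast that \eqref{close} holds and that the right side of \eqref{small} is at most $2^{-n}\delta$. Put
\[
U_0=\sum_{n\ge1}U_0^{*,n}(\cdot-x_n).
\]
Given any radii $R_n$, the points $x_n$ can be chosen so that the sum is locally finite and coincides with its $n$th term on $B(x_n,R_n)$. Then $U_0$ is smooth and has norm $O(\delta)$ in $\cH^{s+d/4}_{ul}\cap\cC^{s+d/4}$. Its solution $U$ exists on $[0,T]$, with a bound in $\cX^{s_d}$ that does not depend on the $x_n$.

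We apply \eqref{wlip}, with $s_d$ in place of $s$, to $U(\cdot+x_n)$ and $U^{*,n}$. Choosing first $L$ and then $R_n$ large, we can make its right side smaller than $\Lambda_n^{-s-2}$. Since $w_{1,0}\le w_{L,0}$, this and \eqref{close} show that $e_n=\eta(t_n,\cdot+x_n)-\eta_{W,n}$ satisfies $\|w_{1,0}e_n\|_{L^2}\les\Lambda_n^{-s-2}$. It follows that
\[
\|S_{\Lambda_n}(\chi e_n)\|_{H^{s+1}}\les\Lambda_n^{-1},\qquad |P_{\Lambda_n}e_n(0)|\les\Lambda_n^{d/2-s-2}.
\]
Comparing with \eqref{large}, we obtain for large $n$
\[
\|U(t_n)\|_{\cH^s_{ul}}\ge cJ_n^{1/4},\qquad\|U(t_n)\|_{\cC^{s-d/2+\eps}}\ge cJ_n^{-1/4}\Lambda_n^{\eps}.
\]
Both quantities tend to infinity while $t_n\to0$. These norms of $U(t)$ are lower semicontinuous in $t$, so their essential suprema over $[0,T']$ are infinite. \qed

\appendix
\section{Calculus in the spaces $X^s$}\label{app}

\subsection{Elementary estimates}
For fixed $R$, the norm $\sup_{x_0}\|\cdot\|_{L^2(B(x_0,R))}$ is invariant under translations. Convolution with an $L^1$ kernel is therefore bounded for it. This has three consequences. First, $S_\ld$ is bounded on $X^s$, uniformly in $\ld$. Second,
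\begin{equation}\label{equiv}
\|f\|_{X^{s+n}}\approx\sum_{|\alpha|\le n}\|\partial^\alpha f\|_{X^s},\qquad n=0,1,2,\dots
\end{equation}
Third, after covering a ball of radius $R$ by balls of radius $\sqrt\mu$,
\begin{equation}\label{ball}
\|\partial^\alpha P_\mu f\|_{L^2(B(x_0,R))}\les\mu^{|\alpha|-s}\big(1+R/\sqrt\mu\big)^{d/2}\|f\|_{X^s}.
\end{equation}
The norm $\|f\|_{X^s}$ is log-convex in $s$ by its definition. This is the interpolation inequality used in the text.

The weights \eqref{weight} satisfy $w(x)\les\langle x-y\rangle^Nw(y)$ and $|\partial^\alpha w|\les w$. Thus $\|wf\|_{H^n}\approx\sum_{|\alpha|\le n}\|w\partial^\alpha f\|_{L^2}$ for integers $n$. Moreover, convolution with $\ld^d\kappa(\ld\,\cdot)$, where $\kappa$ is a Schwartz function, is bounded on $w^{-1}L^2$ uniformly in $\ld$ and $w$. By interpolation between integer orders, for $\rho\ge0$,
\begin{equation}\label{bern}
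\|wP_\ld f\|_{L^2}\les\ld^{-\rho}\|wf\|_{H^\rho},\qquad\|wS_\ld f\|_{H^{\rho+1/2}}\les\ld^{1/2}\|wf\|_{H^\rho}.
\end{equation}
If $L\ge\sqrt\ld$ and $f=f^\flat+f^\sharp$, the first inequality gives, for $\rho,\rho'\ge0$,
\begin{equation}\label{converse}
\|P_\ld f\|_{L^2(B(x_0,\sqrt\ld))}\les\ld^{-\rho}\|wf^\flat\|_{H^\rho}+\ld^{-\rho'}\|f^\sharp\|_{H^{\rho'}}.
\end{equation}

We can now check \eqref{emb}. The inclusion $H^s\subset X^s$ is clear. A ball of radius $\sqrt\ld$ is covered by $O(\ld^{d/2})$ unit balls, which gives $C_*^{s+d/4}\subset X^s$. Together with \eqref{bern} for $L=1$, it also gives $H_{ul}^{s+d/4}\subset X^s$. The inclusion $X^s\subset H^{s'}_{ul}$ follows by summing \eqref{ball} over $\mu$. The inclusion $X^s\subset C_*^{s-d/2}$ is Bernstein's inequality.

\subsection{Splitting at a given scale}
For $\ld$ dyadic and $x_0\in\R^d$ we define
\begin{equation}\label{Pi}
\Pi f=\Pi_{\ld,x_0}f=\sum_{\mu\le\ld}\chi\Big(\frac{x-x_0}{R_\mu}\Big)P_\mu f,\qquad R_\mu=\sqrt\ld\;\frac\ld\mu .
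\end{equation}
Lower frequencies are kept on larger balls because they have larger amplitude.

\begin{lemm}\label{split}
Let $0\le\rho<s$ and $w=w_{L,x_0}$, with $L$ comparable to $\sqrt\ld$. Then
\begin{equation}\label{split1}
\|w(1-S_\ld)f\|_{H^\rho}\les\ld^{\rho-s}\|f\|_{X^s}.
\end{equation}
If in addition $N>s+3d/4$ and $\rho'>s+3d/4$, then
\begin{equation}\label{split2}
\|w(1-\Pi)f\|_{H^\rho}\les\ld^{\rho-s}\|f\|_{X^s},\qquad\|\Pi f\|_{H^{\rho'}}\les\ld^{\rho'-s}\|f\|_{X^s}.
\end{equation}
\end{lemm}

\begin{proof}
Assume $\|f\|_{X^s}=1$. Each dyadic piece below is estimated in $H^n$ for integers $n$, and then for real orders by interpolation.

Let $\mu>\ld$. On the region $\langle(x-x_0)/L\rangle\sim2^i$ we have $w\sim2^{-iN}$. Since $L\les\sqrt\mu$ and $N>d/2$, \eqref{ball} gives
\[
\|wP_\mu f\|_{H^\rho}\les\mu^{\rho-s}\sum_{i\ge0}2^{-i(N-d/2)}\les\mu^{\rho-s}.
\]
Summing over $\mu>\ld$ proves \eqref{split1}.

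Let $\mu\le\ld$, and let $\chi_\mu$ be the cut-off in \eqref{Pi}. Its derivatives are bounded, and $R_\mu/\sqrt\mu=(\ld/\mu)^{3/2}$. By \eqref{ball},
\[
\|\chi_\mu P_\mu f\|_{H^{\rho'}}\les\mu^{\rho'-s}(\ld/\mu)^{3d/4}=\ld^{\rho'-s}(\mu/\ld)^{\rho'-s-3d/4}.
\]
On the region $|x-x_0|\sim2^iR_\mu$ we have $w\les(2^{-i}\mu/\ld)^N$. Hence
\[
\|w(1-\chi_\mu)P_\mu f\|_{H^\rho}\les\mu^{\rho-s}(\mu/\ld)^{N-3d/4}=\ld^{\rho-s}(\mu/\ld)^{N+\rho-s-3d/4}.
\]
In both bounds the exponent of $\mu/\ld$ is positive. Summing over $\mu\le\ld$ and using \eqref{split1} proves \eqref{split2}.
\end{proof}

These estimates apply componentwise to pairs, with $\cH$ and $\cX$ in place of $H$ and $X$. In the text \eqref{split2} is used for scalar indices $s\le6$ and with $\rho'-s\ge r-7/2$. The values $N=d+7$ and $r=3(d+3)/2$ therefore satisfy its hypotheses.

\begin{prop}\label{transfer}
Let $a,b\in\{0,3/2\}$ and $N=d+7$. Let $\mathcal T$ be a linear operator on $w^{-1}\cH^a$, a space which does not depend on $L$ or $x_0$. Suppose that for all $L\ge L_0$ and all $x_0$,
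\[
\|w\mathcal Tu\|_{\cH^b}\le C_0\|wu\|_{\cH^a},\qquad\|\mathcal Tu\|_{\cH^{b+r}}\le C_0\|u\|_{\cH^{a+r}}.
\]
Then $\|\mathcal Tu\|_{\cX^{b+\tau}}\les C_0\|u\|_{\cX^{a+\tau}}$ for $0<\tau\le7/2$.
\end{prop}

\begin{proof}
Assume $\|u\|_{\cX^{a+\tau}}=1$. Fix $\ld$ and $x_0$, and take $L=L_0\sqrt\ld$. By \eqref{split2},
\[
\|w\mathcal T(1-\Pi)u\|_{\cH^b}\les C_0\ld^{-\tau},\qquad\|\mathcal T\Pi u\|_{\cH^{b+r}}\les C_0\ld^{r-\tau}.
\]
We apply \eqref{converse} to this decomposition of $\mathcal Tu$ and take the supremum over $\ld$ and $x_0$.
\end{proof}

In particular, multiplication by functions in a bounded subset of $C_b^\infty$ is uniformly bounded on $\cX^\tau$ for $0<\tau\le7/2$. By \eqref{equiv} and Leibniz' rule, the same holds on $\cX^s$ for every $s>0$.

\end{document}
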